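\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\def\RR{{\mathbb{R}}}
\def\QQ{{\mathbb{Q}}}
\def\ZZ{{\mathbb{Z}}}
\def\HH{{\mathbb{H}}}
\def\cT{{\mathcal{T}}}
\def\cL{{\mathcal{L}}}
\def\cB{{\mathcal{B}}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Lk}{Lk}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem*{Clm}{Claim}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title{Singularities of the combinatorial Ricci flow on 3-manifolds\\
and the normal surfaces they produce}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2005, Luo introduced a combinatorial Ricci flow for the edge lengths of an
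ideally triangulated compact 3-manifold, and posed the problem of understanding
its singularities. We classify them for every triangulation and every initial
metric. A solution that does not converge to the hyperbolic metric either
flattens a tetrahedron, or exists for all time and diverges at rate exactly
$\log t$ or exactly $t$. A divergent solution has a limit direction that depends
only on the triangulation, and this direction is the vector of edge weights of
an embedded normal surface. In the logarithmic case, the surface consists of
essential tori, Klein bottles, annuli, and M\"obius bands. In the linear case,
it consists of spheres, projective planes, and discs. Both cases occur.
The analytic part of the proof is a general theorem on convex functions whose
gradient is globally subanalytic in exponential coordinates: a gradient
trajectory that escapes with vanishing speed is asymptotic to $w\log t$ for a
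nonzero rational vector $w$.
\end{abstract}

MSC-classifications: 57K32, 57Q15, 53E20, 90C25

\section{Introduction}

Combinatorial curvature flows are mostly studied on triangulations that carry
the geometric structure one is looking for, and the aim is then to prove that
the flow converges to it. For the smooth Ricci flow in dimension three, the
failure of convergence is just as informative: the singularities locate the
spheres and tori along which the manifold has to be cut. Here we ask the same
of the combinatorial flow:
\begin{center}
{\it What does the flow find when it does not find a hyperbolic metric?}
\end{center}

The setting is the following. Let $M$ be a compact connected 3-manifold with
nonempty boundary, each component of which has negative Euler characteristic.
Let $\cT$ be an ideal triangulation of $M$ with edge set $E$. Realizing the
tetrahedra as {\em hyperideal tetrahedra} with edge lengths $l\in\RR^E$ gives a
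hyperbolic cone metric on $M$. Its {\em curvature} $K_e(l)$ at an edge $e$ is
$2\pi$ minus the cone angle. As an analogue of the Chow--Luo flow on
surfaces~\cite{ChowLuo}, Luo~\cite{Luo} introduced the
{\em combinatorial Ricci flow}
\begin{equation}\label{eqn:flow}
\dot l(t)=K(l(t)).
\end{equation}
He showed that its equilibria are hyperbolic metrics with totally geodesic
boundary, and that they are local attractors. He left open how singularities
form \cite[Sections 1.1 and 3]{Luo}, and suggested this problem as a route to
Thurston's hyperbolization theorem. Since then, Luo and Yang~\cite{LuoYang} have
extended the potential of (\ref{eqn:flow}) to a convex function on all of
$\RR^E$. With this extension, Xu~\cite{Xu} and Feng, Ge, and Hua~\cite{FGH}
proved that extended versions of the flow converge from every initial value if
$\cT$ is geometric, and \cite{FGH} showed that this is so if all edge valences
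are at least $10$; see also \cite{FengGe}. These results concern convergent
solutions. Divergent solutions have been studied on surfaces, for instance by
Takatsu~\cite{Takatsu}, but we know of no description of them for
(\ref{eqn:flow}).

We give a complete list of the ways in which a solution can end
(Theorem~\ref{thm:main}). If $l(t)$ stays bounded, then it converges, either to
the hyperbolic metric or to a metric with a flat tetrahedron. Otherwise the
solution exists for all time, and
\begin{equation}\label{eqn:rates}
\frac{l(t)}{\log t}\to w\neq 0\qquad\mbox{or}\qquad \frac{l(t)}{t}\to K^*\neq 0,
\end{equation}
where $w$ and $K^*$ depend only on $\cT$. In the first case, a multiple of $w$
counts the intersections of the edges with an embedded normal surface whose
components are essential and have Euler characteristic zero. Thus the flow
exhibits the topological obstruction to a hyperbolic metric. In the second case,
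a multiple of $K^*$ does the same for a normal surface whose components have
positive Euler characteristic.

The paper is arranged as follows. Section~\ref{sec:preliminaries} collects the
facts that we use on tetrahedra, normal surfaces, and subanalytic sets.
Section~\ref{sec:asymptotics} proves (\ref{eqn:rates}). The linear rate is a
classical feature of convex functions. The logarithmic rate, and the absence of
any other rate, are proved in Theorem~\ref{thm:convex} for a general class of
convex functions. Section~\ref{sec:singularities} turns the limit into a
surface. We cut the degenerating tetrahedra across their long necks and glue the
cross-sections (Section~\ref{subsec:necks}), and we prove that the resulting
surface is essential when the curvature tends to zero
(Section~\ref{subsec:essential}). Section~\ref{subsec:examples} gives solutions
of both divergent types, and Section~\ref{subsec:cusped} treats manifolds with
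torus boundary.

We do not construct a surgery that removes a flat tetrahedron, so our results
do not yield a new proof of hyperbolization.

\section{Preliminaries}\label{sec:preliminaries}

The Euclidean inner product and norm are written $\langle\cdot,\cdot\rangle$ and
$\|\cdot\|$. Exponentials and logarithms of vectors are taken coordinatewise.
The letters $i,j,k,m$, when used for vertices, denote the four vertices of a
tetrahedron in some order.

\subsection{Hyperideal tetrahedra}

A {\em truncated tetrahedron} has twelve vertices, four triangles $\Delta_i$,
and four hexagons $H_{ijk}$. It has six {\em interior edges}
$ij=H_{ijk}\cap H_{ijm}$ and twelve {\em boundary edges} $\Delta_i\cap H_{ijk}$.
The triangulation $\cT$ presents $M$ as a union of truncated tetrahedra glued
along hexagons, and $E$ is the set of classes of interior edges. Faces and edges
of a tetrahedron are always understood before gluing.

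A {\em hyperideal tetrahedron} is a compact convex polyhedron in $\HH^3$ of this
combinatorial type whose hexagons are right-angled. Its dihedral angles at
boundary edges are $\pi/2$, and its dihedral angle $\alpha_{ij}$ at $ij$ equals
the angle of $\Delta_i$ at the end of $ij$. By \cite{BaoBonahon}, the possible
vectors $(\alpha_{ij})$ form the interior of the polytope
\[
\cB:=\{\theta\in\RR^6\mid \theta\ge 0,\ \theta_{ij}+\theta_{ik}+\theta_{im}\le\pi
\mbox{ for every } i\}.
\]
Let $l_{ij}$ be the length of $ij$, and put $c_{ij}:=\cosh l_{ij}$ and
$s_{ij}:=\sinh l_{ij}$. The length $b$ of $\Delta_i\cap H_{ijk}$ satisfies
\begin{equation}\label{eqn:hexagon}
\cosh b=\frac{c_{ij}c_{ik}+c_{jk}}{s_{ij}s_{ik}},
\end{equation}
and $\cos\alpha_{ij}$ equals
\begin{equation}\label{eqn:phi}
\phi_{ij}:=\frac{c_{ik}c_{im}+c_{jk}c_{jm}+c_{ij}(c_{ik}c_{jm}+c_{im}c_{jk})-s_{ij}^2c_{km}}
{\sqrt{G_{ijk}G_{ijm}}},
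\end{equation}
where $G_{ijk}:=2c_{ij}c_{ik}c_{jk}+c_{ij}^2+c_{ik}^2+c_{jk}^2-1\ge 4$.
Note that $\phi_{ij}=1$ if $l_{ij}=0$. For arbitrary $l\in\RR^6$, define
$\alpha_{ij}(l)$ by replacing negative lengths by $0$, moving $\phi_{ij}$ to the
nearest point of $[-1,1]$, and taking $\arccos$. Let $\cL\subseteq\RR_{>0}^6$ be
the open set of length vectors of hyperideal tetrahedra.

\begin{Prop}[{Luo and Yang \cite[Section 4]{LuoYang}}]\label{prop:LY}\
\begin{itemize}
\item[(1)] If $l\in\RR_{>0}^6\setminus\cL$, then $\alpha(l)$ is $\pi$ on two
opposite edges and $0$ on the other four.
\item[(2)] There is a convex $C^1$ function $\cov:\RR^6\to\RR$ with
$\nabla\cov=\alpha$.
\end{itemize}
\end{Prop}

A tetrahedron whose length vector lies in $\partial\cL\cap\RR^6_{>0}$ is called
{\em flat}. By (1) and continuity, the closure of $\alpha(\RR^6)$ is $\cB$.

An {\em angle assignment} $\theta$ on $\cT$ is a choice of a point of $\cB$ for
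each tetrahedron. Let $K^\theta_e$ be $2\pi$ minus the sum of its angles around
$e\in E$. We call $\theta$ a {\em semi-angle structure} if $K^\theta=0$. Every
$l\in\RR^E$ gives a vector $l_\sigma\in\RR^6$ for each tetrahedron $\sigma$,
hence an angle assignment $\alpha(l)$ and a curvature $K(l):=K^{\alpha(l)}$.
Then
\begin{equation}\label{eqn:F}
K=-\nabla F,\qquad F(l):=\sum_\sigma \cov(l_\sigma)-2\pi\sum_{e\in E}l_e.
\end{equation}
Luo's flow is (\ref{eqn:flow}) on the open set
$\cL(\cT):=\{l\mid l_\sigma\in\cL\mbox{ for all }\sigma\}$. The same equation on
$\RR^E$ is the {\em extended flow}. Since $K_e(l)=2\pi$ whenever $l_e\le0$, the
extended flow preserves $\RR^E_{>0}$, and every zero of $K$ lies in
$\RR^E_{>0}$.

\subsection{Normal surfaces}

We use normal surfaces with boundary in the manner of \cite{Lackenby}. A
{\em normal disc} in a truncated tetrahedron is a properly embedded disc whose
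boundary misses the vertices, crosses the edges transversally, and meets each
face in at most one arc and in no closed curve. Each arc must join two distinct
sides of its face, and these sides must be non-adjacent if the face is a
hexagon. The type of a normal disc is determined by the way it splits the twelve
vertices into two sets.

A {\em normal surface} is a properly embedded surface $S\subseteq M$ that meets
each tetrahedron in normal discs. Its {\em weight vector} is
$\wt(S):=(|S\cap e|)_{e\in E}$. Suppose that we give each disc type a
nonnegative integer multiplicity, and that the discs in each tetrahedron can be
placed disjointly. They glue to a normal surface if the {\em matching equations}
hold: each type of arc in each glued hexagon occurs equally often on the two
sides.

Let $\theta\in\cB$, and put $\theta_e:=\pi/2$ for boundary edges $e$. We call a
normal disc $\delta$ {\em $\theta$-Euclidean} if
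\begin{itemize}
\item[(E1)] the sum of $\pi-\theta_e$ over the edges $e$ crossed by $\delta$ is
$2\pi$, and
\item[(E2)] $\theta_{ij}=0$ whenever an arc of $\delta$ in $\Delta_i$ cuts off
the corner at the end of $ij$.
\end{itemize}
For an angle assignment $\theta$, a normal surface is {\em $\theta$-Euclidean}
if all its discs are. Give the corners of such a surface the angles $\theta_e$.
The discs have no curvature by (E1), and each vertex on $\partial S$ has total
angle $\pi$. The combinatorial Gauss--Bonnet formula therefore reads
\begin{equation}\label{eqn:GB}
2\pi\chi(S)=\langle K^\theta,\wt(S)\rangle.
\end{equation}

\subsection{Subanalytic sets}

A set or a map is {\em globally subanalytic} if it is definable in the real
field with restricted analytic functions; see \cite{DriesMiller}. This class
contains the semialgebraic maps and $\arccos:[-1,1]\to[0,\pi]$, and it is closed
under composition. We need a version of the polyhedrality of logarithmic limit
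sets \cite{Alessandrini,Bergman} that controls the error terms.

\begin{Lem}\label{lem:cones}
Let $A\subseteq\RR^n$ be a nonempty closed set such that $\exp(A)$ is globally
subanalytic. Then there is a finite union $C$ of rational polyhedral cones such
that
\begin{itemize}
\item[(1)] $A$ lies within bounded distance of $C$, and
\item[(2)] for each $c\in C$ there are $b\in\RR^n$ and $a_1,a_2,\ldots\in A$ with
$a_k=kc+b+o(1)$.
\end{itemize}
\end{Lem}

\begin{proof}
Define $\psi:\RR^n\to(0,1)^n$ by applying $z\mapsto e^z/(1+e^z)$ to each
coordinate. The closure $Z$ of $\psi(A)$ is a compact subanalytic set, and
$Z\cap(0,1)^n=\psi(A)$. By the uniformization theorem \cite[Theorem 0.1]{BM},
$Z=\varphi(N)$ for a compact real analytic manifold $N$ and an analytic map
$\varphi$. Discard the components of $N$ on which some coordinate $\varphi_i$ is
identically $0$ or $1$; the image still contains $\psi(A)$. By resolution of
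singularities \cite[Section 4]{BM}, we may assume that $N$ is covered by
finitely many coordinate cubes $[-1,1]^d$ on which every $\varphi_i$ and every
$1-\varphi_i$ is a monomial times a nowhere vanishing analytic function.

At the points $y$ of such a cube with all coordinates nonzero, we have
\begin{equation}\label{eqn:monomial}
\psi^{-1}(\varphi(y))=\sum_{j=1}^d(-\log|y_j|)\,v_j+g(y),
\end{equation}
where $v_j\in\ZZ^n$ and $g$ is continuous on the closed cube. The points
(\ref{eqn:monomial}), taken over all cubes, form a dense subset of $A$. Let $C$
be the union, over the cubes, of the cones generated by $v_1,\ldots,v_d$. Then
(1) holds. For (2), write $c=\sum_j\lambda_jv_j$ with $\lambda_j\ge0$ and take
$y_j=e^{-k\lambda_j}$. These points converge in the cube, so $g(y)$ converges.
\end{proof}

\section{Asymptotics of the flow}\label{sec:asymptotics}

\subsection{Convex functions with subanalytic gradient}

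Let $f:\RR^n\to\RR$ be a convex $C^1$ function. The closure $D_f$ of
$\nabla f(\RR^n)$ is convex, and its support function is the recession function
of $f$ \cite[Sections 13 and 23]{Rockafellar}. Let $p^*$ be the minimum-norm
point of $D_f$. We consider the gradient flow
\begin{equation}\label{eqn:GF}
\dot x(t)=-\nabla f(x(t)).
\end{equation}

\begin{Thm}\label{thm:convex}
Let $x(t)$ be any solution of (\ref{eqn:GF}).
\begin{itemize}
\item[(1)] $\nabla f(x(t))\to p^*$ and $x(t)/t\to-p^*$.
\item[(2)] If $f$ has a minimizer, then $x(t)$ converges to a minimizer.
\item[(3)] Suppose that $p^*=0$, that $f$ has no minimizer, and that
$y\mapsto\nabla f(\log y)$ is globally subanalytic on $\RR^n_{>0}$. Then
$x(t)/\log t$ converges to a vector $w\in\QQ^n\setminus\{0\}$ that does not
depend on $x(0)$.
\end{itemize}
\end{Thm}

Only (3) is new. Part (2) is standard \cite{Brezis}. Part (1) goes back to
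Crandall and Pazy (see \cite{Pazy}), and Hirai and Sakabe~\cite{HiraiSakabe}
proved a version of it on Hadamard manifolds. Asymptotics of the form $w\log t$
are known for particular functions, such as logistic losses on separable data
\cite{Soudry} and the potentials of quiver representations \cite{HKKP}. For
definable functions, Do, Jentzen, and Kuckuck~\cite{DJK} recently proved that
unbounded gradient trajectories have a limit direction. Our application also
needs the limit to be rational, since it has to count intersection points.

We recall the basic properties of (\ref{eqn:GF}) from \cite{Brezis}. Solutions
are unique and exist for all $t\ge0$. The distance between two solutions is
nonincreasing, and so is the speed $\|\nabla f(x(t))\|$. For every $z\in\RR^n$,
\begin{equation}\label{eqn:EVI}
\frac{d}{dt}f(x(t))=-\|\nabla f(x(t))\|^2,\qquad
\frac12\frac{d}{dt}\|x(t)-z\|^2\le f(z)-f(x(t)).
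\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
(1). The solution starting at $z$ has speed at most $\|\nabla f(z)\|$ and stays
within bounded distance of $x(t)$. As $z$ is arbitrary,
$\limsup\|x(t)\|/t\le\|p^*\|$. The vector $(x(0)-x(t))/t$ is an average of
gradients and so lies in $D_f$. Hence it converges to $p^*$. Let $\kappa$ be the
limit of the speed. For every $z$,
\[
f(x(0))-\kappa^2t\ \ge\ f(x(t))\ \ge\ f(z)-\|\nabla f(z)\|\,\|x(t)-z\|.
\]
Dividing by $t$ gives $\kappa^2\le\|\nabla f(z)\|\|p^*\|$ in the limit. Thus
$\kappa\le\|p^*\|$, and $\nabla f(x(t))\to p^*$.

(2). By (\ref{eqn:EVI}), the distance to each minimizer is nonincreasing, and
$f(x(t))\to\min f$. So $x(t)$ has an accumulation point, this point is a
minimizer, and $x(t)$ converges to it.

(3). Apply Lemma~\ref{lem:cones} to
\[
A:=\{(z,\tau)\in\RR^n\times\RR\mid \tau\ge0,\ \|\nabla f(z)\|\le e^{-\tau}\},
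\]
and put $V:=\{v\mid (v,1)\in C\}$. This is a finite union of rational polyhedra.
It is nonempty, because $p^*=0$ makes $\tau$ unbounded on $A$.

For $v\in V$, Lemma~\ref{lem:cones}~(2) gives points $z_k=kv+b+o(1)$ with
$\|\nabla f(z_k)\|=O(e^{-k})$. If $v=0$, then $b$ would be a minimizer. Hence
$0\notin V$. By convexity,
\[
f(z_k)-f(y)\le\|\nabla f(z_k)\|\,\|z_k-y\|\qquad(y\in\RR^n).
\]
For fixed $y$ the right-hand side tends to $0$, so $f(z_k)\to\inf f$. Taking
$y=z_{k+1}$ and summing over $k$, we see that $\inf f$ is finite and that
$f(z_k)-\inf f=O(e^{-k})$. From now on let $\inf f=0$. We have found, for each
$v\in V$, a sequence with
\begin{equation}\label{eqn:zk}
z_k=kv+b+o(1),\qquad f(z_k)=O(e^{-k}).
\end{equation}
There is a converse.

\begin{Clm}
If $\tau_k\to\infty$, $y_k/\tau_k\to v$, and $f(y_k)\le e^{-\tau_k}$, then
$v\in V$.
\end{Clm}

To see this, run the flow from $y_k$ for time $T=e^{\tau_k}$. By
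(\ref{eqn:EVI}), the integral of the squared speed is at most $1/T$. So the
endpoint $y_k'$ satisfies $\|y_k'-y_k\|\le1$ by the Cauchy--Schwarz inequality,
and $\|\nabla f(y_k')\|\le1/T$ by the monotonicity of the speed. Thus
$(y_k',\tau_k)\in A$, and $(y_k,\tau_k)$ lies within bounded distance of $C$.
Dividing by $\tau_k$ gives $(v,1)\in C$, which proves the claim.

Applying the claim to convex combinations of two sequences (\ref{eqn:zk}) shows
that $V$ is convex. Let $w$ be its minimum-norm point. It is nonzero, and it is
rational, being the minimum-norm point of a rational polyhedron. Fix a sequence
(\ref{eqn:zk}) for $v=w$. Integrating (\ref{eqn:EVI}) with $z=z_k$ and
$k=\lceil\log t\rceil$ gives
\[
\tfrac12\|x(t)-z_k\|^2+tf(x(t))\le\tfrac12\|x(0)-z_k\|^2+tf(z_k)=O(\log^2t).
\]
Hence $x(t)/\log t$ is bounded, and by the claim its accumulation points lie in
$V$. Since $\langle w,v\rangle\ge\|w\|^2$ on $V$, we get
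\begin{equation}\label{eqn:lower}
\langle w,x(t)\rangle\ge(\|w\|^2-o(1))\log t.
\end{equation}
Put $d_k:=\|x(e^k)-z_k\|$, so that $d_k=O(k)$. For $e^k\le t\le e^{k+1}$, we
integrate (\ref{eqn:EVI}) from $e^k$ to $t$ with $z=z_{k+1}$ and obtain
\begin{align*}
\|x(t)-z_{k+1}\|^2&\le\|x(e^k)-z_{k+1}\|^2+O(1)\\
&=d_k^2+2\langle z_k-x(e^k),\,w+o(1)\rangle+O(1)\ \le\ d_k^2+o(k),
\end{align*}
where the equality uses $z_{k+1}-z_k=w+o(1)$ and the last step uses
(\ref{eqn:lower}). With $t=e^{k+1}$ this says $d_{k+1}^2\le d_k^2+o(k)$, so
$d_k=o(k)$. The same inequality for general $t$ now gives $x(t)/\log t\to w$.
\end{proof}

\subsection{Edge lengths along the extended flow}

Recession functions are additive. So, by (\ref{eqn:F}), the closure of
$K(\RR^E)$ is the polytope of all vectors $K^\theta$, where $\theta$ ranges over
the angle assignments. Let $K^*$ be its minimum-norm point. Then
$K^*\in\pi\QQ^E$, and $K^*=0$ if and only if $\cT$ has a semi-angle structure.
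By (\ref{eqn:phi}), each $\alpha_{ij}$ is the arccosine of a semialgebraic
function of $e^l$. Theorem~\ref{thm:convex} therefore applies to $F$.

\begin{Cor}\label{cor:rates}
Every solution of the extended flow satisfies $K(l(t))\to K^*$. Moreover,
exactly one of the following holds.
\begin{itemize}
\item[(1)] Every solution converges to a zero of $K$.
\item[(2)] $K^*=0$, and there is $w\in\QQ^E\setminus\{0\}$ such that
$l(t)/\log t\to w$ for every solution.
\item[(3)] $K^*\ne0$, and $l(t)/t\to K^*$ for every solution.
\end{itemize}
\end{Cor}

Some edges may shrink while others grow, and by (\ref{eqn:hexagon}) a short
interior edge forces long boundary edges. These do not outgrow the interior
edges.

\begin{Lem}\label{lem:diameter}
Let $l(t)$ be a solution of the extended flow in $\RR^E_{>0}$, and let
$R(t)\ge1$ be a nondecreasing function with $\|l(t)\|=O(R(t))$. At the times $t$
with $l(t)\in\cL(\cT)$, every tetrahedron has diameter $O(R(t))$.
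\end{Lem}

\begin{proof}
Regard $\phi_{ij}$ as a smooth function of the six hyperbolic cosines, on
$[1,\infty)^6$. It equals $1$ where $c_{ij}=1$, and its derivative in $c_{ij}$
is bounded by a polynomial. Hence $1-\phi_{ij}\le(c_{ij}-1)e^{O(R(t))}$ at all
times $s\le t$. It follows that there is a constant $\gamma$ such that
$K_e(l(s))>0$ whenever $s\le t$ and $l_e(s)\le e^{-\gamma R(t)}$. Therefore
$l_e(t)\ge\min\{l_e(0),e^{-\gamma R(t)}\}$. By (\ref{eqn:hexagon}), all boundary
edges have length $O(R(t))$, and the lemma follows.
\end{proof}

\section{Singularities and normal surfaces}\label{sec:singularities}

We call a connected properly embedded surface $S\subseteq M$ with $\chi(S)\le0$
{\em essential} if it is $\pi_1$-injective, and if every path in $S$ with ends
on $\partial S$ that is homotopic in $M$ into $\partial M$ is also homotopic in
$S$ into $\partial S$. Both homotopies are required to fix the ends. Our main
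result is the following.

\begin{Thm}\label{thm:main}
Let $l(t)$, $0\le t<T\le\infty$, be a maximal solution of (\ref{eqn:flow}) in
$\cL(\cT)$. Exactly one of the following holds.
\begin{itemize}
\item[(I)] $T=\infty$, and $l(t)$ converges in $\cL(\cT)$ to a hyperbolic metric
with totally geodesic boundary.
\item[(II)] As $t\to T$, $l(t)$ converges to a point of $\RR^E_{>0}$ at which
some tetrahedron is flat.
\item[(III)] $T=\infty$, $K(l(t))\to0$, and $l(t)/\log t\to w\ne0$. A positive
multiple of $w$ is the weight vector of a normal surface, each component of
which is an essential torus, Klein bottle, annulus, or M\"obius band.
\item[(IV)] $T=\infty$, $K(l(t))\to K^*\ne0$, and $l(t)/t\to K^*$. A positive
multiple of $K^*$ is the weight vector of a normal surface, each component of
which is a sphere, a projective plane, or a disc.
\end{itemize}
For a given $\cT$, at most one of (I), (III), and (IV) occurs, and the vectors
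$w$ and $K^*$ do not depend on $l(0)$.
\end{Thm}

The surfaces in (IV) are normal, but we do not claim that they are
topologically nontrivial. Those in (III) cannot exist in a compact hyperbolic
manifold with totally geodesic boundary. Hence:

\begin{Cor}
Suppose that $M$ has a hyperbolic metric with totally geodesic boundary, and
that $\cT$ has no normal sphere, projective plane, or disc. Then every solution
of (\ref{eqn:flow}) converges to the hyperbolic metric or flattens a
tetrahedron.
\end{Cor}

The closest earlier results concern manifolds with torus boundary and involve no
flow. Kang and Rubinstein~\cite{KangRubinstein} and Luo and
Tillmann~\cite{LuoTillmann} showed by linear programming duality that angle
structures are obstructed by solutions of the matching equations, which need not
represent embedded surfaces. Tillmann~\cite{Tillmann} related degenerating
solutions of the gluing equations to spun-normal surfaces. For our flow, the
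cone angles change with time, interior edges can shrink to zero, and the
surfaces can have boundary.

The theorem rests on the next two propositions.

\begin{Prop}\label{prop:necks}
Let $l^n\in\cL(\cT)$ and $R_n\to\infty$. Suppose that the tetrahedra of $l^n$
have diameter $O(R_n)$, that $\alpha(l^n)\to\theta$, and that $l^n/R_n$
converges to a nonzero vector $u$ proportional to a rational vector. Then a
positive multiple of $u$ is the weight vector of a $\theta$-Euclidean normal
surface.
\end{Prop}

\begin{Prop}\label{prop:essential}
If $\theta$ is a semi-angle structure, then every connected $\theta$-Euclidean
normal surface has Euler characteristic zero and is essential.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Continue $l(t)$ to all $t\ge0$ by the extended flow. If $T<\infty$, then $l(T)$
is a positive vector on the boundary of $\cL(\cT)$, and (II) holds. Let
$T=\infty$, and apply Corollary~\ref{cor:rates}. In its case (1), the limit is a
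zero of $K$, hence positive, and lies in the closure of $\cL(\cT)$. This gives
(I) or (II).

In cases (2) and (3), let $u$ be $w$ and $K^*$, and let $R(t)$ be $\log(t+e)$
and $t+1$, respectively. Choose $t_n\to\infty$ such that $\alpha(l(t_n))$
converges to an angle assignment $\theta$. Then $K^\theta=K^*$. By
Lemma~\ref{lem:diameter} and Proposition~\ref{prop:necks}, there is a
$\theta$-Euclidean normal surface $S$ whose weight vector is a positive multiple
of $u$. Discard the components of $S$ that meet no interior edge. In case (2),
Proposition~\ref{prop:essential} gives (III). In case (3), $S$ meets only edges
with $K_e^*>0$. By (\ref{eqn:GB}), each component has positive Euler
characteristic, which gives (IV). The last assertion follows from
Corollary~\ref{cor:rates}.
\end{proof}

\begin{Rem}
The proof uses only a sequence of times. So the conclusions of (III) and (IV)
also hold for every unbounded solution of the extended flow that visits
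$\cL(\cT)$ at arbitrarily large times.
\end{Rem}

\subsection{Necks of degenerating tetrahedra}\label{subsec:necks}

Rescaled configurations in hyperbolic space converge to configurations in trees,
as in Bestvina's treatment of degenerating hyperbolic
structures~\cite{Bestvina}. We apply this to the vertices of one tetrahedron at
a time.

A {\em split} $s$ of a finite set is a partition into two nonempty parts. Let
$\rho_s(v,v')$ be $1$ if $s$ separates $v$ from $v'$, and $0$ otherwise. Two
splits are {\em compatible} if a part of one contains a part of the other. We
use Buneman's theorem~\cite{Buneman}: a pseudometric $\rho$ on a finite set that
satisfies the four-point condition can be written uniquely as
\begin{equation}\label{eqn:Buneman}
\rho=\sum_{s}x_s\rho_s,
\end{equation}
with $x_s>0$ and pairwise compatible splits $s$. Equivalently, $\rho$ is induced
by a map to a metric tree that has one edge of length $x_s$ for each $s$.

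\begin{Lem}\label{lem:neck}
Let $Q_n$ be hyperideal tetrahedra whose dihedral angles converge to
$\theta\in\cB$. Let $R_n\to\infty$, and suppose that the distances between their
twelve vertices, divided by $R_n$, converge to a pseudometric $\rho$. Then
$\rho$ has the form (\ref{eqn:Buneman}), and each split in it is the split of a
$\theta$-Euclidean normal disc. Any numbers of copies of these discs can be
placed disjointly.
\end{Lem}

\begin{proof}
The four-point condition holds in $\HH^3$ up to an additive constant, so it
holds for $\rho$. Let $s=\{U,U'\}$ be one of the splits, and pick vertices
$a\in U$ and $a'\in U'$. Let $r$ be the distance in the tree from $a$ to the
edge $s$. Let $\gamma_n$ be the geodesic line through the vertices $a$ and $a'$
of $Q_n$, parametrized by signed distance from $a$ toward $a'$.

Suppose that a vertex $v$ has distance $h$ from $\gamma_n$ and projects
orthogonally to $\gamma_n(p)$. Then $d(a,v)=|p|+h+O(1)$ and
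$d(a',v)=|d(a,a')-p|+h+O(1)$. Hence the point of $[0,d(a,a')]$ nearest to $p$ is
\[
\tfrac12\bigl(d(a,v)+d(a,a')-d(a',v)\bigr)+O(1).
\]
Divided by $R_n$, this has a limit that is at most $r$ for $v\in U$, and at
least $r+x_s$ for $v\in U'$. Put $o_n:=\gamma_n((r+x_s/2)R_n)$. The vertices in
$U$ and those in $U'$ thus project to opposite sides of $o_n$, at distances from
$o_n$ that tend to infinity.

Use the Klein model with center $o_n$ and with $\gamma_n$ as the vertical
diameter. Planes orthogonal to $\gamma_n$ are horizontal, so the vertices in $U$
converge to one pole and those in $U'$ to the other. For large $n$, the
equatorial plane cuts $Q_n$ in a convex polygon $\delta_n$, whose corners lie on
the edges joining $U$ to $U'$. These edges converge to the vertical diameter.
Hence $\delta_n$ shrinks to the center, and the edges become orthogonal to it.
The angle of $\delta_n$ on an edge $e$ therefore tends to $\theta_e$. The
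exterior angles of $\delta_n$ add up to $2\pi$ plus its area, and in the limit
we obtain (E1).

By convexity, $\delta_n$ meets each face in at most one arc. Suppose that this
arc joins two sides with a common vertex $v$. Its length tends to $0$ and its
distance from $v$ tends to infinity. So the angle of the face at $v$ tends to
$0$. This is impossible in a right-angled hexagon, which shows that $\delta_n$
is a normal disc. In a triangle it gives (E2).

It remains to place the discs. Extend the map from the vertices to the tree over
the 1-skeleton, sending each edge linearly onto a path. For each copy of the
disc with split $s$, choose a point inside the tree edge $s$, all these points
being distinct. The preimage of such a point $z$ has one point on each edge
crossed by the disc, and we take these as its corners. If a face contains two of
them, they cut its boundary into two arcs that map to the two sides of $z$. The
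preimages in that face of any other chosen point lie in only one of these arcs.
Hence the arcs of all the discs can be drawn disjointly in every face. The
resulting disjoint curves bound disjoint discs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:necks}]
After passing to a subsequence, Lemma~\ref{lem:neck} applies to every
tetrahedron. Give the disc with split $s$ the real multiplicity $x_s$.
Evaluating (\ref{eqn:Buneman}) at the two ends of an interior edge $e$ shows
that the discs crossing $e$ have total multiplicity $u_e$.

Now restrict (\ref{eqn:Buneman}) to the six vertices of a hexagon $H$. The
splits that remain nontrivial are those of the discs that meet $H$. They are
still compatible, and each determines the type of the corresponding arc. By
uniqueness in Buneman's theorem, the total multiplicity of each arc type depends
only on the restriction of $\rho$ to the vertices of $H$. Hexagons are convex
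and are glued by isometries, so this restriction is the same on both sides. Thus
the matching equations hold.

After rescaling $u$, the matching equations and the prescribed edge weights form
a rational linear system in the multiplicities of the discs just found. It has a
nonnegative real solution, and hence a nonnegative rational one. Clearing
denominators gives the required surface.
\end{proof}

\subsection{Euclidean surfaces are essential}\label{subsec:essential}

For manifolds with torus boundary, Proposition~\ref{prop:essential} has
counterparts for closed and spun-normal surfaces in
\cite{KangRubinstein,TillmannTropical}. To handle surfaces with boundary, and
angles equal to $0$ or $\pi$, we use the weight test \cite{Gersten} in the dual
spine. We first record three properties of the discs.

\begin{Lem}\label{lem:discs}
Let $\theta\in\cB$, and let $\delta$ be a $\theta$-Euclidean normal disc.
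\begin{itemize}
\item[(1)] If $\delta$ meets both hexagons at an interior edge $e$ and
$\theta_e>0$, then $\delta$ crosses $e$.
\item[(2)] If $\delta$ meets $\Delta_i$ and $H_{ijk}$, then it crosses
$\Delta_i\cap H_{ijk}$.
\item[(3)] If $\delta$ meets $\Delta_i$ and $H_{jkm}$, then it crosses every
interior edge $e$ of $H_{jkm}$ with $\theta_e=\pi$.
\end{itemize}
\end{Lem}

\begin{proof}
Each triangle met by $\delta$ contributes $\pi$ to the sum in (E1), so there are
at most two of them. An arc in $H_{ijk}$ that starts on $\Delta_i$ ends on $jk$,
on $\Delta_j$, or on $\Delta_k$.

Suppose that $\delta$ meets no triangle. Only (1) has to be checked. It is clear
if $\delta$ crosses the three edges at a vertex. Otherwise $\delta$ crosses all
interior edges except an opposite pair $ij,km$. By (E1), the four crossed angles
add up to $2\pi$. The six angles add up to at most $2\pi$, so
$\theta_{ij}=\theta_{km}=0$.

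Suppose that $\delta$ meets only $\Delta_i$, and cuts off the corner at $ij$.
Then it runs through $\Delta_i$, $H_{ijk}$, $H_{jkm}$, $H_{ijm}$ and crosses
$jk$ and $jm$. This gives (2). We have $\theta_{ij}=0$ by (E2), which gives (1).
By (E1), $\theta_{jk}+\theta_{jm}=\pi$. This excludes $\theta_{km}=\pi$ and
gives (3).

Suppose that $\delta$ meets $\Delta_i$ and $\Delta_j$. By (E1), every interior
edge that it crosses has angle $\pi$, so no two of them lie in one hexagon. Each
of the two portions of $\partial\delta$ from $\Delta_i$ to $\Delta_j$ is
therefore a single arc, or a pair of arcs meeting on $km$. At most one portion
is of the second kind. If there is none, the hexagons met are $H_{ijk}$ and
$H_{ijm}$, and $\theta_{ij}=0$ by (E2). Otherwise we may assume that $\delta$
runs through $\Delta_i$, $H_{ijk}$, $\Delta_j$, $H_{jkm}$, $H_{ikm}$. Then
$\theta_{km}=\pi$, and the four interior edges adjacent to $km$ have angle $0$.
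In both cases (1)--(3) follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:essential}]
Let $S$ be the surface. We have $\chi(S)=0$ by (\ref{eqn:GB}).

Let $X$ be the spine dual to $\cT$, a deformation retract of $M$. It has a
vertex for each tetrahedron, an edge for each glued hexagon, and a 2-cell for
each $e\in E$. The link of a vertex is the complete graph on the four hexagons
of the tetrahedron, and the edges of the link correspond to the interior edges
$e$. Give the corresponding corner of $X$ the {\em weight} $\pi-\theta_e\ge0$.
Since $K^\theta=0$, the weights of a 2-cell with $d$ corners add up to
$(d-2)\pi$. Two distinct interior edges of a hexagon have a common vertex index,
so their angles add up to at most $\pi$. Hence:
\begin{itemize}
\item[(a)] An immersed path with at least two edges in a link has weight at
least $\pi$.
\item[(b)] An immersed cycle in a link has weight at least $2\pi$.
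\end{itemize}
For cycles of length at least four, (b) follows from (a). For length three, it
is a defining inequality of $\cB$.

Let $Y_S$ be the 2-complex with a vertex for each disc of $S$, an edge for each
arc of $S$ in a glued hexagon, and a 2-cell for each point of $S$ on an interior
edge. It is a deformation retract of $S$. The inclusion of $S$ induces a map
$Y_S\to X$ that sends open cells homeomorphically to open cells. The triangles
of $\partial M$ give in the same way a complex $Y_\partial$ and a map
$Y_\partial\to X$. Here $\Delta_i$ plays the role of a disc crossing $ij$, $ik$,
and $im$, and the conclusion of Lemma~\ref{lem:discs}~(1) holds for it
trivially.

Suppose that $S$ is not essential. Then there is a disc diagram (van Kampen
diagram) $D\to X$ of one of the following kinds.
\begin{itemize}
\item[(A)] The boundary of $D$ is the image of a closed edge path $p$ in $Y_S$
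that is not null-homotopic in $Y_S$.
\item[(B)] The boundary of $D$ is the image of $pq^{-1}$, where $p$ and $q$ are
as follows. There are discs $\delta_0,\delta_1$ of $S$, with arcs
$\beta_0,\beta_1$ in triangles. The path $p$ runs in $Y_S$ from $\delta_0$ to
$\delta_1$, and $q$ runs in $Y_\partial$ from the triangle of $\beta_0$ to that
of $\beta_1$. The path in $S$ from $\beta_0$ to $\beta_1$ along $p$ is not
homotopic into $\partial S$.
\end{itemize}
Among all such data, choose one for which $D$ has the fewest 2-cells, and then
the shortest boundary. Then $D$ is reduced, so its vertex links immerse in those
of $X$. Also $D$ is not a point. This is clear in (A). In (B) we would have
$\delta_0=\delta_1$, and $\beta_0=\beta_1$ because a disc meets a triangle in at
most one arc.

Pull the weights back to $D$, and for a vertex $v$ put
\[
\kappa(v):=2\pi-\pi\chi(\Lk v)-(\mbox{total weight of }\Lk v).
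\]
The 2-cells have no curvature, so the Gauss--Bonnet formula for diagrams
\cite{McCammondWise} gives $\sum_v\kappa(v)=2\pi$. By (a) and (b), $\kappa(v)>0$
is possible only in two situations:
\begin{itemize}
\item $v$ is the tip of a spur, that is, $\Lk v$ is a point. Then
$\kappa(v)=\pi$.
\item $\Lk v$ is a single corner, over an interior edge $e$ with $\theta_e>0$.
Then $\kappa(v)=\theta_e\le\pi$.
\end{itemize}
In both situations the boundary path passes through $v$ exactly once.

Suppose that it does so at a vertex $\delta$ of $p$, other than an end of $p$ in
case (B). At a spur, $p$ enters and leaves $\delta$ through the same hexagon,
and hence through the same arc. We can delete this backtrack, which shortens the
boundary. At a single corner, $\delta$ meets both hexagons at $e$, so it crosses
$e$ by Lemma~\ref{lem:discs}~(1). The 2-cell of $D$ at $v$ then lifts to $Y_S$,
compatibly with the two edges of $p$ at $v$. Replacing one of these edges by the
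rest of the boundary of the lifted cell changes $p$ by a homotopy and removes a
2-cell from $D$. We call this {\em pushing} $p$ across the cell. Both operations
contradict minimality. The same argument applies to $q$.

This rules out (A). In (B), only the two junctions of $p$ and $q$ can have
positive curvature. They must therefore be distinct vertices with $\kappa=\pi$,
and in particular both paths are nontrivial. Consider the junction at
$\delta_0$, and let $\beta_0\subseteq\Delta_i$. Let $H$ and $H'$ be the hexagons
through which $p$ and $q$ leave the tetrahedron of $\delta_0$. Note that $H'$ is
adjacent to $\Delta_i$.

If the junction is a spur, then $H=H'$. By Lemma~\ref{lem:discs}~(2), the arc of
$\delta_0$ in $H$ shares an endpoint with $\beta_0$. Replace $\beta_0$ by the
next arc of $\partial S$ beyond this endpoint, and delete the first edges of $p$
and $q$. This gives data of kind (B) with a shorter boundary.

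Otherwise the junction is a single corner over $e=H\cap H'$, and $\theta_e=\pi$.
If $e$ ends on $\Delta_i$, then the 2-cell lifts to $Y_\partial$ along the first
edge of $q$, and we push $q$ across it. If not, then $H$ is the hexagon opposite
to $\Delta_i$, and $\delta_0$ crosses $e$ by Lemma~\ref{lem:discs}~(3). The
2-cell then lifts to $Y_S$ along the first edge of $p$, and we push $p$ across
it. Each case contradicts minimality.
\end{proof}

\subsection{Examples}\label{subsec:examples}

We show that (III) and (IV) occur. Take a convex polyhedron $P$ with an integer
label $n_e\ge2$ on each edge, and triangulate it using only its edges and
diagonals of its faces. Give the diagonals the label $1$. Let $W$ be the Coxeter
group with a generator for each face of $P$, in which the generators of two
faces sharing an edge $e$ have a product of order $n_e$, and all other pairs of
distinct generators have a product of infinite order. Truncate the vertices of
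$P$, and glue copies indexed by $W$ along the original faces \cite{Davis}. The
quotient by a torsion-free normal subgroup of finite index is an ideally
triangulated compact 3-manifold $M$. Its boundary components cover the
reflection orbifolds of the vertex links of $P$. In both examples below these
orbifolds are hyperbolic.

Start the extended flow at a positive $W$-invariant vector. The solution remains
invariant by uniqueness. Its curvature at $e$ is $2\pi-2n_e\Theta_e$, where
$\Theta_e$ is the sum of the angles at $e$ in one copy of $P$. Suppose that, for
all large $t$, no two opposite angles of a tetrahedron equal $\pi$. By
Proposition~\ref{prop:LY}~(1), the solution then lies in $\cL(\cT)$ from some
time on, and restarting it there gives a solution of Luo's flow with $T=\infty$.

\paragraph{Logarithmic divergence.}
Let $P$ be a pyramid with apex $0$ and base $1234$, divided into the tetrahedra
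$0123$ and $0134$. Label the edges $12$ and $34$ by $2$, and the other six by
$5$. In $0123$ put
\[
\theta_{12}=\theta_{13}=\pi/2,\qquad\theta_{01}=0,\qquad
\theta_{02}=\theta_{03}=\theta_{23}=\pi/5,
\]
and carry these angles to $0134$ by the half-turn of the pyramid. This is a
semi-angle structure, so $K^*=0$ and $\Theta_e\to\pi/n_e$. Each pair of opposite
edges contains an edge at the apex, whose label is $5$. So the solution
eventually stays in $\cL(\cT)$, and its limit, if it had one, would lie in
$\cL(\cT)$ too. At such a limit, the angles at $12$ and $34$ would be $\pi/2$
and the two angles at $13$ would add up to $\pi$. Then the angle sum at vertex
$1$ of $0123$, or at vertex $3$ of $0134$, would be at least $\pi$. This is
impossible in a hyperideal tetrahedron, so (III) holds.

\paragraph{Linear divergence.}
Let $P$ be a prism with triangles $abc$ and $a'b'c'$, divided into the
tetrahedra $abcc'$, $abb'c'$, and $aa'b'c'$. Label $aa'$, $bb'$, $cc'$ by $2$,
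and the other six edges by $5$. Assign the following angles, in units of
$\pi/9$, to the edges that join the two triangles.
\[
\begin{array}{c|cccccc}
 & aa' & bb' & cc' & ab' & bc' & ac'\\ \hline
abcc'   &   &   & 4 &   & 3 & 2\\
abb'c'  &   & 4 &   & 5 & 5 & 4\\
aa'b'c' & 4 &   &   & 3 &   & 2
\end{array}
\]
Let the remaining angles be $\pi/5$ in the first and third tetrahedra, and $0$
in the second. This is an angle assignment $\theta$ with $K^\theta=(2\pi/9)v$,
where $v$ is the indicator vector of the copies of the six edges in the table.
For any angle assignment, the three row sums are at most $\pi$, $2\pi$, and
$\pi$, and $\theta$ attains these bounds. So
$\langle K^{\theta'},v\rangle\ge\langle K^\theta,v\rangle$ for all $\theta'$,
which means that $K^*=K^\theta\ne0$. Every $\Theta_e$ now has a limit of at most
$8\pi/9$. So the solution eventually stays in $\cL(\cT)$, and (IV) holds.

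\begin{Question}
In case (III), do the thick parts of the cone metrics converge to the hyperbolic
pieces of the characteristic decomposition of $M$?
\end{Question}

\subsection{Manifolds with torus boundary}\label{subsec:cusped}

Finally, let $\partial M$ consist of tori. Here the flow (\ref{eqn:flow}) is
defined with decorated ideal tetrahedra, whose edge lengths are arbitrary real
numbers; see \cite{XuCusped}. For a tetrahedron, let
$\lambda_1(l),\lambda_2(l),\lambda_3(l)$ be the sums of $l$ over the three pairs
of opposite edges. The dihedral angle on the $r$-th pair is the angle opposite
to the $r$-th side of a Euclidean triangle with sides $e^{\lambda_r(l)/2}$. If
the strict triangle inequalities fail, the angle opposite to the longest side is
$\pi$ and the others are $0$. With this convention $-K$ is again the gradient of
a convex $C^1$ function on $\RR^E$, and the closure of $K(\RR^E)$ is $\pi$ times
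a rational polytope \cite[Sections 2 and 3]{LuoYang}. The angles are globally
subanalytic in $e^l$, so Corollary~\ref{cor:rates} holds without change.

In this setting the limit direction can be interpreted whether or not the
tetrahedra flatten. A {\em normal class} is a nonnegative real solution of the
matching equations for triangles and quadrilaterals. Its weight vector and its
Euler characteristic are defined by the usual linear formulas.

\begin{Thm}\label{thm:cusped}
Suppose that the extended flow does not converge, and let $u$ be $w$ or $K^*$ as
in Corollary~\ref{cor:rates}. For all large $c$, the vector $u+c{\bf 1}$ is the
weight vector of a normal class that has a positive quadrilateral coordinate and
Euler characteristic $\langle K^*,u\rangle/2\pi$. If all tetrahedra are
nondegenerate at arbitrarily large times, then $c$ can be chosen so that a
multiple of this class is an embedded normal surface.
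\end{Thm}

\begin{proof}
In each tetrahedron, give the quadrilateral disjoint from the $r$-th pair of
edges the multiplicity
\[
q_r:=\tfrac12\bigl(\max_{r'}\lambda_{r'}(u)-\lambda_r(u)\bigr).
\]
After subtracting the edge weights of these quadrilaterals from $u+c{\bf1}$, the
three sums over opposite edges are equal. The remainder therefore has the form
$(y_i+y_j)_{ij}$, with $y\ge0$ for large $c$. Take the $y_i$ as triangle
coordinates. The matching equations hold, because the arcs in a triangular face
are determined by the weights of its sides.

Let $\theta$ be an accumulation point of the angles. If $q_r>0$, then the $r$-th
side of the Euclidean triangle becomes negligible compared with the longest one,
so $\theta$ vanishes on the $r$-th pair. Hence all the discs used satisfy (E1),
and the Euler characteristic is $\langle K^*,u+c{\bf1}\rangle/2\pi$ by
(\ref{eqn:GB}).

Applied to the vertex-linking tori, (\ref{eqn:GB}) shows that every $K(l)$ is
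orthogonal to their weight vectors. So are $K^*$ and $u$. These weight vectors
add up to $2\cdot{\bf1}$, so $\langle K^*,{\bf1}\rangle=0$. If all $q_r$
vanished, then $u$ would be a linear combination of these weight vectors, and
hence zero. Thus some $q_r$ is positive.

If the triangle inequalities hold at arbitrarily large times, then in each
tetrahedron the maximum of the $\lambda_r(u)$ is attained at least twice. So
only one type of quadrilateral is used. Choosing $c$ commensurable with the
entries of $u$ makes a multiple of the class integral.
\end{proof}

\end{document}
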